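\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
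\newcommand{\buil}{\mathscr{B}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\Zb}{Z^0_{\mathrm b}}
\newcommand{\resk}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Unicity and non-unicity of types for tame supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a supercuspidal representation of a reductive $p$-adic group obtained from Yu's construction. The unicity conjecture predicts that every type for $\pi$ on a maximal compact subgroup is induced from Yu's type. We show that it is false for symplectic groups over every non-archimedean local field of odd residual characteristic. On the other hand, for $p$ large in terms of the rank, we prove it, up to a necessary adjustment by a component group, whenever the smallest depth in the datum is at least $8$. We prove it at all depths when the datum is unramified. For symplectic groups the bound $8$ can be replaced by $1$, and this is optimal.
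\end{abstract}
\maketitle

\section{Introduction}

Let $G=\bG(F)$ be a connected reductive group over a non-archimedean local field, and let $\pi$ be an irreducible supercuspidal representation of $G$. A \emph{type} for $\pi$ is an irreducible representation of a compact open subgroup which occurs in $\pi$ and its unramified twists, and in no other irreducible representation \cite{BushnellKutzko1998}. From one type we obtain others by conjugating and by inducing to larger compact subgroups. The conjecture known as the \emph{unicity of types} says that these operations, applied to a standard type, produce every type on a maximal compact subgroup (Conjecture~\ref{conj:unicity}).

The conjecture was proved by G.~Henniart for $\GL_2$ \cite{Henniart2002} and by V.~Pa\v{s}k\=unas for $\GL_n$ \cite{Paskunas2005}. P.~Latham treated essentially tame representations of $\mathrm{SL}_n$ \cite{Latham2018} and representations of depth zero \cite{Latham2017}. Latham and M.~Nevins proved it for toral representations of simply connected groups, provided that the torus is unramified or that the depth exceeds a constant depending on the torus \cite{LN19}. Y.~Yamamoto proved it for inner forms of $\GL_n$ under an unramifiedness hypothesis \cite{Yamamoto2019}. The last two papers also show that the types on a maximal compact subgroup need not be conjugate to one another. The types in those examples are induced from the standard one, so they are consistent with the conjecture.

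We work with the representations constructed by J.K.~Yu \cite{Yu2001}. These exhaust the supercuspidal representations of a tamely ramified group when $p$ does not divide the order of the Weyl group \cite{Fintzen2021b}. A datum includes twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^d=G$, a vertex $x$ of the building $\buil(G^0)$, and characters of depths $r_0<r_1<\cdots$; put $s_i=r_i/2$. It determines a type $(J,\lambda=\sigma\otimes\kappa)$ and subgroups
\[
H_{s_0+}\subseteq H_+\subseteq J_+\subseteq J_0\subseteq J,
\]
with $J/J_+=G^0_x/G^0_{x,0+}$ and $J_0/J_+=G^0_{x,0:0+}$. On restricting $\pi$ to maximal compact subgroups one obtains Mackey components $\tau(z)$ attached to points $z\in\buil(G)$. We call $z$ \emph{typical} if $\tau(z)$ contains a type for $\pi$.

The closest earlier work is the paper \cite{LN21} of Latham and Nevins, which recasts the conjecture as the statement that $J$ fixes the typical points. It gives two obstructions. A point $z$ is not typical if the image of $J_0\cap G_z$ in $G^0_{x,0:0+}$ lies in a proper parabolic subgroup. Nor is it typical if some point of the geodesic $[x,z]$ is fixed by $H_+\cap G_{x,t+}$ but moved by a certain central subgroup of depth $t$. Our first result gives stronger constraints. Throughout, $p$ is odd and $p_0\geq5$ is a constant depending only on the absolute rank of $\bG$.

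\begin{maintheorem}[see Sections~\ref{sec:positive}, \ref{sec:finite} and \ref{sec:distance}]\label{thm:1}
Let $z$ be a typical point.
\begin{enumerate}[(i)]
\item We have $H_+=(H_+\cap G_z)H_{s_0+}$.
\item If $p>p_0$, then $J_0\cap G_z$ maps onto $G^0_{x,0:0+}$.
\item If $p\geq5$ and $r_0\geq2$, then $G_{x,4}$ fixes $z$.
\end{enumerate}
\end{maintheorem}

Part (i) contains the second obstruction of \cite{LN21} for $t\leq s_0$, with all of $H_+$ in place of a central subgroup. Part (ii) extends the first from subgroups of proper parabolic subgroups to all proper subgroups. For large $p$, this removes the need to identify the ``sufficiently small'' subgroups of \cite[\S10]{LN21}. From Theorem~\ref{thm:1} we deduce the following, in which $\Zb$ is the maximal compact subgroup of the centre of $G^0$.

\begin{maintheorem}[see Section~\ref{sec:unicity}]\label{thm:2}
Let $p>p_0$, and suppose that one of the following holds:
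\begin{enumerate}[(a)]
\item $r_0\geq8$;
\item $G=\Sp_{2n}(F)$ and $r_0\geq1$;
\item $\bG^0$ becomes a Levi subgroup of $\bG$ over an unramified extension.
\end{enumerate}
Then every typical point is fixed by $\Zb J_0$. Up to conjugacy, every type for $\pi$ on a maximal compact subgroup is induced from a pair $(BJ_+,\xi\otimes\kappa)$, where $\Zb G^0_{x,0}\subseteq B\subseteq G^0_x$ and $\xi$ is an irreducible component of $\sigma|_B$.

If $G^0_x=\Zb G^0_{x,0}$, or if \textup{(c)} holds, then Conjecture~\ref{conj:unicity} holds as stated. In case \textup{(c)} the types for $\pi$ on maximal compact subgroups form a single conjugacy class.
\end{maintheorem}

The pair $(BJ_+,\xi\otimes\kappa)$ is the one attached in \cite{KimYu2017} to the datum with $(B,\xi)$ in place of $(G^0_x,\sigma)$. One must allow $B\neq G^0_x$ (Example~\ref{ex:component}), and some condition on $p$ is needed (Example~\ref{ex:three}). In case (a) we nevertheless classify the types for every $p\geq5$. Most importantly, the condition on the depth cannot be dropped.

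\begin{maintheorem}[see Section~\ref{sec:counter}]\label{thm:3}
Let $F$ have odd residual characteristic, let $e\geq4$ be a power of $2$, and let $G=\Sp_{3e}(F)$. There are a datum with $G^0$ a torus and $r_0=1-3/e$, a maximal compact subgroup $K$, and a type $(K,\tau)$ for the corresponding representation $\pi$, such that $(K,\tau)$ contains no $G$-conjugate of $(J_+,\kappa)$. In particular, Conjecture~\ref{conj:unicity} is false for $\Sp_{12}(F)$, and the constant $1$ in Theorem~\ref{thm:2}\textup{(b)} cannot be lowered.
\end{maintheorem}

We do not determine all the types for ramified data of small depth.

Let us indicate the methods. As in \cite{Paskunas2005,LN19,LN21}, we modify $\lambda$ without changing its restriction to $J\cap G_z$. There, the aim is to show that the modified representation does not occur in $\pi$. For the modifications we need, it may well occur. We show that its isotypic space must then overlap with that of the type. This produces a second typical point, and projection to $\buil(G^0)$ shows that the two points cannot both be typical. That proves Theorem~\ref{thm:1}(i). For (ii) we realize the image of $J_0\cap G_z$ inside stabilizers of vectors in small modular representations, and use cuspidality. For (iii) we write the projection onto a root space as a polynomial of degree four in a Cartan subalgebra. Theorem~\ref{thm:3} comes from a maximal compact subgroup which cuts out a hyperplane in one of Yu's symplectic spaces.

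Sections~\ref{sec:notation} to \ref{sec:yu} contain notation and preliminaries on buildings, types and Yu's construction. Section~\ref{sec:mackey} introduces typical points. The three parts of Theorem~\ref{thm:1} are proved in Sections~\ref{sec:positive}, \ref{sec:finite} and \ref{sec:distance}. We deduce Theorem~\ref{thm:2} in Section~\ref{sec:unicity} and give the counterexamples in Section~\ref{sec:counter}.

\section{Notation}\label{sec:notation}

The field $F$ has ring of integers $\mathfrak o$, maximal ideal $\mathfrak p=\varpi\mathfrak o$, and residue field $\resk$ of order $q$ and odd characteristic $p$. Its valuation satisfies $\val\varpi=1$ and is extended to algebraic extensions, including the maximal unramified extension $F^{\un}$. The group $\bG$ splits over a tame extension of $F$. Algebraic groups over $F$ are written in bold, and their rational points in italics. Sans-serif letters denote finite groups; when these are groups of $\resk$-points, the algebraic group is underlined.

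Representations are smooth and complex, except for the modules in Section~\ref{sec:finite}. We write ${}^gH=gHg^{-1}$, and ${}^g\rho$ for the conjugate of a representation $\rho$. Restrictions and inflations are left implicit. Given compact subgroups $K,U$ with representations $\tau,\mu$, we say that $(K,\tau)$ \emph{contains} $(U,\mu)$ if $U\subseteq K$ and $\Hom_U(\mu,\tau)\neq0$.

\section{Bruhat--Tits theory}\label{sec:buildings}

Let $\buil(G)$ be the enlarged building, and $[w]$ the image of $w\in\buil(G)$ in the reduced building $\buil^{\red}(G)$. Both are complete CAT(0) spaces. The stabilizer $G_w$ is the unique maximal compact subgroup of $G_{[w]}$, and every maximal compact subgroup of $G$ has the form $G_w$. An element fixing two points fixes the geodesic between them. We identify the building of a tame twisted Levi subgroup with its image in $\buil(G)$.

The Moy--Prasad filtrations are written $G_{w,t}$ and $\g_{w,t}$, and $G_{w,t:t+}=G_{w,t}/G_{w,t+}$. The group $G_{w,0+}$ fixes a neighbourhood of $w$. For $t>0$ there is a $G_w$-equivariant isomorphism $G_{w,t:t+}\cong\g_{w,t:t+}$, and $G_{w,t}=G\cap\bG(E)_{w,t}$ when $E/F$ is tame \cite[\S\S1--2]{Yu2001}. For $X\in\g(E)$ put
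\[
v_w(X)=\sup\{t\mid X\in\g(E)_{w,t}\}.
\]
On each apartment of $\buil(\bG,E)$ this is a minimum of finitely many affine functions of $w$. Hence it is continuous and concave in $w$.

\begin{lemma}\label{lem:weight}
Let $\bS$ be an elliptic maximal torus of $\bG$, split by a tame Galois extension $E$, and let $x\in\buil(G)$ lie in its apartment over $E$. If $X\in\g(E)$ is a weight vector for $\bS$, possibly of weight zero, then $v_w(X)\leq v_x(X)$ for all $w\in\buil(G)$.
\end{lemma}

\begin{proof}
We may assume that the residue field of $E$ has at least four elements. The fixed point set of $\bS(E)_0$ in $\buil^{\red}(\bG,E)$ is then the apartment of $\bS$ \cite[3.6.1]{Tits1979}. As $\bS$ is elliptic, $[x]$ is the only Galois-fixed point of this apartment. The bounded set $\bS(E)_0[w]$ is stable under $\bS(E)_0$ and $\Gal(E/F)$, so its circumcentre is $[x]$. Thus $[x]$ lies in every closed convex set containing $\bS(E)_0[w]$. Since $\bS(E)_0$ multiplies $X$ by units, one such set is $\{w'\mid v_{w'}(X)\geq v_w(X)\}$.
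\end{proof}

\begin{lemma}\label{lem:coprime}
Let $C\subset G$ be a finite group of order prime to $p$ whose connected centralizer $\mathbf M$ is a tame twisted Levi subgroup. Let $U$ be a compact open pro-$p$ subgroup normalized by $C$. If $C\subseteq UG_z$, then the orbit $Uz$ meets $\buil(M)$.
\end{lemma}

\begin{proof}
The group $C$ preserves the finite set $Uz$, on which $U$ acts transitively through a $p$-group. By Glauberman's lemma on coprime actions \cite[Lemma 13.8]{Isaacs1976}, $C$ fixes a point of $Uz$. Finally, $\buil(G)^C=\buil(M)$ by \cite[Theorem 1.9]{PrasadYu2002}.
\end{proof}

\section{The theory of types}\label{sec:types}

Let $\pi$ be an irreducible supercuspidal representation of $G$; from now on, \emph{type} means a type for $\pi$. For an irreducible representation $\mu$ of a compact open subgroup $U$, let $\eps_\mu$ be the corresponding idempotent of the Hecke algebra of $G$. It is supported on $U$, where it is a positive multiple of $u\mapsto\tr\mu(u^{-1})$. It acts on each representation as the projection onto the $\mu$-isotypic space.

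\begin{lemma}\label{lem:overlap}
Let $(K,\tau)$ be a type, and let $\mu$ be an irreducible representation of a compact open subgroup $U$. If $\Hom_{K\cap U}(\tau,\mu)\neq0$, then $\pi(\eps_\tau)\pi(\eps_\mu)\neq0$.
\end{lemma}

\begin{proof}
The value $(\eps_\tau*\eps_\mu)(1)$ is a positive multiple of $\dim\Hom_{K\cap U}(\tau,\mu)$. A non-zero element of the Hecke algebra acts non-trivially on some irreducible representation \cite[2.20]{BZ1976}. So $\pi'(\eps_\tau)\pi'(\eps_\mu)\neq0$ for some irreducible $\pi'$. This $\pi'$ contains $\tau$, and is therefore an unramified twist of $\pi$. Such a twist does not change the action of compact subgroups.
\end{proof}

\section{Yu types}\label{sec:yu}

\subsection{Data and their groups}
We follow the notation of \cite{LN21}. Fix a cuspidal datum $\Sigma=(\vec\bG,x,\sigma,\vec r,\vec\phi)$. It consists of:
\begin{itemize}
\item a tame twisted Levi sequence $\bG^0\subsetneq\dots\subsetneq\bG^d=\bG$, such that the centre $\mathbf Z^0$ of $\bG^0$ is anisotropic modulo the centre of $\bG$;
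\item a vertex $x$ of $\buil(G^0)$;
\item an irreducible representation $\sigma$ of $G^0_x/G^0_{x,0+}$ whose restriction to $\sG:=G^0_{x,0:0+}$ is cuspidal;
\item characters $\phi^i$ of $G^i$, where for $i<d$ the character $\phi^i$ is $G^{i+1}$-generic of depth $r_i$, and $0<r_0<\dots<r_{d-1}$.
\end{itemize}
We assume that $d\geq1$; for $d=0$ one has a twist of a depth-zero representation, treated in \cite{Latham2017}. Put $s_i=r_i/2$ and $s_{-1}=0$, and define
\begin{gather*}
J_+=G^0_{x,0+}G^1_{x,s_0}\cdots G^d_{x,s_{d-1}},\qquad
H_+=G^0_{x,0+}G^1_{x,s_0+}\cdots G^d_{x,s_{d-1}+},\\
H_{s_0+}=H_+\cap G_{x,s_0+},\qquad J_0=G^0_{x,0}J_+,\qquad J=G^0_xJ_+,\qquad\tilde J=G^0_{[x]}J_+.
\end{gather*}
All of these are normal in $\tilde J$, and $J$ contains every compact subgroup of $\tilde J$. We also need Yu's groups $\cJ^{i+1}=(G^i,G^{i+1})_{x,(r_i,s_i)}\subseteq J_+$ and $\cJ^{i+1}_+=(G^i,G^{i+1})_{x,(r_i,s_i+)}\subseteq H_{s_0+}$.

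\subsection{The representations}
For $i<d$, the character $\phi^i$ of $G^i_{[x]}$ extends to a character $\hat\phi^i$ of $G^i_{[x]}G_{x,s_i+}$. On $G_{x,s_i+}/G_{x,r_i+}\cong\g_{x,s_i+}/\g_{x,r_i+}$ it is obtained by projecting to $\g^i$ along the other root spaces. In particular, it is trivial on $\cJ^{j+1}_+$ for $j>i$. Put $\hat\phi^d=\phi^d$. The \emph{simple character} $\theta=\prod_i\hat\phi^i$ of $H_+$ is invariant under $\tilde J$.

Yu constructs a representation $\kappa$ of $\tilde J$ which is irreducible on $J_+$ and $\theta$-isotypic on $H_+$; see also \cite[\S3]{HM2008}. Choose an irreducible representation $\tilde\sigma$ of $G^0_{[x]}/G^0_{x,0+}=\tilde J/J_+$ containing $\sigma$, and put
\[
\lambda=\sigma\otimes\kappa,\qquad\tilde\lambda=\tilde\sigma\otimes\kappa,\qquad\pi=\cInd_{\tilde J}^G\tilde\lambda.
\]
Then $\pi$ is irreducible and supercuspidal, and $(J,\lambda)$ is a type for it (\cite[\S15]{Yu2001}, \cite{Fintzen2021a}). The components of $\tilde\lambda|_J$ are the $\tilde J$-conjugates of $\lambda$. Writing $\cV$ for the space of $\tilde\lambda$, the space of $\pi$ is $\bigoplus_{g\in G/\tilde J}g\cV$.

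The next two lemmas are in substance part of the proof that $\pi$ is irreducible \cite{Yu2001,Fintzen2021a}; compare \cite[\S5]{HM2008}. We prove them in the form that we need.

\begin{lemma}\label{lem:intertwine}
If $g\in G$ intertwines $\theta|_{H_{s_0+}}$, then $g\in JG^0J$.
\end{lemma}

\begin{proof}
Suppose that $g\in G^{j+1}$. On $\cJ^{j+1}_+$ the character $\theta$ is the product of $\hat\phi^j$ and a character of $G^{j+1}$. Hence $g$ intertwines $\hat\phi^j|_{\cJ^{j+1}_+}$. By \cite[Theorem 9.4]{Yu2001}, this forces $g\in\cJ^{j+1}g'\cJ^{j+1}$ for some $g'\in G^j$. Since $J$ normalizes $\theta|_{H_{s_0+}}$, the element $g'$ also intertwines this character. Now use descending induction on $j$.
\end{proof}

\begin{lemma}\label{lem:isotypic}
The $(H_+,\theta)$-isotypic subspace of $\pi$ is $\cV$.
\end{lemma}

\begin{proof}
Suppose not. By Mackey theory and Lemma~\ref{lem:intertwine}, there are $g\in G^0$ with $[gx]\neq[x]$ and a non-zero vector of $\cV$ on which $\tilde J\cap{}^gH_+$ acts by ${}^g\theta$. Choose an apartment of $\buil(G^0)$ containing $x$ and $x'=gx$. The vector $x'-x$ defines a proper parabolic subgroup of $G$. Let $N$ be its unipotent radical, whose weights are positive on $x'-x$, and let $\bar P$ be the opposite parabolic subgroup. We claim that
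\begin{equation}\label{eq:N}
N\cap\tilde J=(N\cap G^0_{[x]})(N\cap G^1_{x,s_0})\cdots(N\cap G^d_{x,s_{d-1}}).
\end{equation}
Put $\tilde J^i=G^0_{[x]}G^1_{x,s_0}\cdots G^i_{x,s_{i-1}}$ and let $n\in N\cap\tilde J^{i+1}$. By the Iwahori decomposition of $G^{i+1}_{x,s_i}$, we can write $n=hbn'$ with $h\in\tilde J^i$, $b\in\bar P\cap G^{i+1}_{x,s_i}$ and $n'\in N\cap G^{i+1}_{x,s_i}$. Then $h=(nn'^{-1})b^{-1}$ lies in $G^i\cap N\bar P=(G^i\cap N)(G^i\cap\bar P)$. Thus $b\in G^i_{x,s_i}$, and $nn'^{-1}=hb\in\tilde J^i$. This proves \eqref{eq:N}.

The $i$th factor of \eqref{eq:N} lies in $G^i_{x',s_{i-1}+}$, so $N\cap\tilde J\subseteq{}^gH_+$. The character ${}^g\theta$ is the simple character formed from $\vec\phi$ at $x'$. It is trivial on each factor, because each $\phi^j$ is trivial on $N\cap G^j$ and the projections $\g\to\g^j$ preserve the Lie algebra of $N$. Hence $\cV^{N\cap\tilde J}\neq0$. The direct summand $\cInd_{N\cap\tilde J}^N\cV$ of $\pi|_N$ therefore has non-zero $N$-coinvariants. This contradicts the supercuspidality of $\pi$.
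\end{proof}

\section{Mackey theory}\label{sec:mackey}

Here is the statement under study; see \cite{LN19} and \cite[Conjecture 6.1]{LN21}.

\begin{conjecture}[Unicity of types]\label{conj:unicity}
Every type $(K,\tau)$ with $K$ a maximal compact subgroup contains a $G$-conjugate of $(J,\lambda)$.
\end{conjecture}

For $z\in\buil(G)$, the $G_z$-span of $\cV$ in $\pi$ is the \emph{Mackey component}
\[
\tau(z)=\Ind_{J\cap G_z}^{G_z}\tilde\lambda.
\]
When $z=g^{-1}y$, it contains the representation called $\tau(y,g)$ in \cite{LN21}.

\begin{definition}
The point $z$ is \emph{typical} if $\tau(z)$ contains a type. Equivalently, there is a type $(G_z,\tau)$ with $\pi(\eps_\tau)\cV\neq0$.
\end{definition}

Conjugating, we see that for any type $(G_z,\tau)$ and any $g\in G$,
\begin{equation}\label{eq:move}
\pi(\eps_\tau)g\cV\neq0\quad\Longrightarrow\quad g^{-1}z\text{ is typical}.
\end{equation}
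In particular, the set of typical points is stable under $\tilde J$. Also, every type on a maximal compact subgroup is conjugate to a component of some $\tau(z)$.

Let $\sB_z$ be the image of $J\cap G_z$ in $J/J_+$. Let $\sA_z=\sB_z\cap\sG$, which is the image of $J_0\cap G_z$. These groups depend only on the orbit $J_+z$.

\begin{proposition}\label{prop:xi}
Let $\tau\subseteq\tau(z)$ be a type. There is an irreducible representation $\xi$ of $\sB_z$ such that $\Hom_{J\cap G_z}(\tau,\xi\otimes\kappa)\neq0$ and every component of $\Ind_{\sB_z}^{J/J_+}\xi$ occurs in $\tilde\sigma$. Moreover:
\begin{enumerate}[(i)]
\item $\sB_z$ contains the image of $\Zb$;
\item every component of $\Ind_{\sA_z}^{\sG}\xi$ occurs in $\tilde\sigma$;
\item $\sA_z\cap\sN\neq1$ for the unipotent radical $\sN$ of each proper parabolic subgroup of $\sG$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Frobenius reciprocity, some component $\xi$ of $\tilde\sigma|_{\sB_z}$ has the first property. Let $\rho$ be a component of $\Ind_{\sB_z}^{J/J_+}\xi$. The irreducible representation $\rho\otimes\kappa$ of $J$ contains $\xi\otimes\kappa$, so it occurs in $\pi$ by Lemma~\ref{lem:overlap}. It lies in $\cV$ by Lemma~\ref{lem:isotypic}. Applying $\Hom_{J_+}(\kappa,-)$ shows that $\rho$ occurs in $\tilde\sigma$.

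The group $\Zb$ acts on $\tilde\sigma$ by a character, hence on $\Ind_{\sB_z}^{J/J_+}\xi$ by scalars. It therefore preserves the space of functions supported on $\sB_z$, which gives (i). The representation in (ii) is a summand of the restriction of $\Ind_{\sB_z}^{J/J_+}\xi$ to $\sG$. In particular it is cuspidal, whereas it would have $\sN$-fixed vectors if $\sA_z\cap\sN=1$. This gives (iii).
\end{proof}

The following consequence is due to Latham and Nevins \cite[Theorem 1]{LN21}. We include a proof, since we do not assume that $G_z$ is maximal.

\begin{proposition}\label{prop:projection}
If $z$ is typical, then $[x]$ is the point of $\buil^{\red}(G^0)\subseteq\buil^{\red}(G)$ nearest to $[z]$.
\end{proposition}

\begin{proof}
We may assume that $[z]\neq[x]$. The conclusion holds if and only if the geodesic from $[x]$ to $[z]$ makes an angle of at least $\pi/2$ with every geodesic in $\buil^{\red}(G^0)$ issuing from $[x]$; see \cite[II.1--II.2]{BH1999}. So it suffices to prove it for a point $z'\in(x,z]$ close to $x$. We take $z'$ to be fixed by $G_{x,0+}$, and so close that its projection $w\in\buil^{\red}(G^0)$ lies in a facet with $[x]$ in its closure.

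Let $hj\in J_0\cap G_z$, with $h\in G^0_{x,0}$ and $j\in J_+$. Both $hj$ and $j$ fix $z'$, so $h$ fixes $z'$, and hence $w$. Thus $\sA_z$ lies in the parabolic subgroup $G^0_{w,0}/G^0_{x,0+}$. If $w\neq[x]$, this subgroup is proper and meets the unipotent radical of an opposite parabolic subgroup trivially. That contradicts Proposition~\ref{prop:xi}(iii).
\end{proof}

\section{Typical points and the simple character}\label{sec:positive}

We now prove Theorem~\ref{thm:1}(i), which needs no further hypothesis on $p$ or on the datum.

\begin{theorem}\label{thm:positive}
If $z$ is typical, then $H_+=(H_+\cap G_z)H_{s_0+}$.
\end{theorem}

\begin{proof}
Let $\tau\subseteq\tau(z)$ be a type, and suppose that $H'=(H_+\cap G_z)H_{s_0+}$ is a proper subgroup of $H_+$. Choose a non-trivial irreducible component $\rho$ of $\Ind_{H'}^{H_+}1$, and put $\mu=\rho\otimes\theta$. Since $H_{s_0+}$ is normal, $\mu$ is $\theta$-isotypic on $H_{s_0+}$. Both $\tau$ and $\mu$ contain $\theta$ on $H_+\cap G_z$. Hence $\pi(\eps_\tau)\pi(\eps_\mu)\neq0$ by Lemma~\ref{lem:overlap}.

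For a double coset $D\in H_+\backslash G/\tilde J$, let $\cV_D$ be the sum of the spaces $g\cV$ with $g\in D$. The operator $\pi(\eps_\mu)$ preserves each $\cV_D$. So there is a single $D$ for which
\[
\pi(\eps_\mu)\cV_D\neq0\qquad\text{and}\qquad\pi(\eps_\tau)\cV_D\neq0.
\]
By the second condition we can choose $g\in D$ with $\pi(\eps_\tau)g\cV\neq0$. Then $g^{-1}z$ is typical, by \eqref{eq:move}. By the first condition, $\Hom_{H_+\cap{}^gJ}(\mu,{}^g\tilde\lambda)\neq0$, so $g$ intertwines $\theta|_{H_{s_0+}}$. Lemma~\ref{lem:intertwine} gives $g=jhj'$ with $j,j'\in J$ and $h\in G^0$.

The points $z_1=j^{-1}z$ and $h^{-1}z_1=j'g^{-1}z$ are both typical. By Proposition~\ref{prop:projection}, both project to $[x]$. The projection is $G^0$-equivariant, so $h\in G^0_{[x]}$. Therefore $g\in\tilde J$ and $\cV_D=\cV$. But $\cV$ is $\theta$-isotypic on $H_+$, so it does not contain $\mu$. This is a contradiction.
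\end{proof}

Since $J_+=H_+(J_+\cap G_{x,s_0})$, the theorem has the following consequence:
\begin{equation}\label{eq:Jplus}
\text{a typical point which is fixed by $G_{x,s_0}$ is fixed by $J_+$.}
\end{equation}

\section{The image in the reductive quotient}\label{sec:finite}

Fix a maximal $\resk$-torus $\underline\sT$ of $\underline\sG$ contained in a Borel subgroup defined over $\resk$. It is the reduction of a maximal $F^{\un}$-split torus $\bT$ of $\bG^0$ which is defined over $F$ and whose apartment contains $x$. Let $\mathbf M$ be the centralizer of $\bT$ in $\bG$. This section proves the following form of Theorem~\ref{thm:1}(ii).

\begin{theorem}\label{thm:finite}
Let $p>p_0$. If $z$ is typical, then $\sA_z=\sG$, and the orbit $J_+z$ meets $\buil(M)$.
\end{theorem}

\subsection{The constant $p_0$}
Let $n$ be the absolute rank of $\bG$. Put $X=X^*(\bT)=X^*(\underline\sT)$. The Frobenius endomorphism acts on $X$ as $q\varphi$, where $\varphi$ has finite order $f$. Let $\Omega\subset X$ be the set of weights of $\bT$ on the Lie algebra of $\bG$. Each space $\sV_t=\g_{x,t:t+}$ is an algebraic representation of $\underline\sG$, of dimension at most $\dim\bG$, with weights in $\Omega$.

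For given $n$ there are, up to isomorphism, only finitely many possibilities for $X$ together with $\varphi$, $\Omega$, and the roots and coroots of $\underline\sG$. Indeed, the centralizer of $\bT$ in $\bG^0$ is a maximal torus of $\bG$. By the Jordan--Zassenhaus theorem, its root datum with the actions of inertia and Frobenius belongs to a finite list. This determines $X$, $\varphi$ and $\Omega$. The roots of $\underline\sG$ lie in $\Omega$, and their reflections are induced by elements of the absolute Weyl group.

Let $m$ be the largest order of a finite subgroup of $\GL_n(\Z)$. We choose $p_0\geq5$, depending only on $n$, so that the following hold for $p>p_0$.
\begin{enumerate}[(P1)]
\item Every exterior power of every $\sV_t$ has dimension at most $p-3$, and its weights $\nu$ satisfy $f|\langle\nu,\alpha^\vee\rangle|<p$ for all coroots $\alpha^\vee$ of $\underline\sG$.
\item No non-zero $a\in\Omega$ is trivial on a subgroup of $\sT$ of index at most $2^nm$.
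\end{enumerate}
To see that (P2) can be arranged, suppose that $a$ is trivial on a subgroup of index $j$. Then $ja=(q\varphi-1)b$ for some non-zero $b\in X$. For a $\varphi$-invariant norm this gives $j\|a\|\geq(q-1)\|b\|$, which bounds $q$ in terms of $j$ and $n$.

For the rest of this section, $p>p_0$ and $z$ is typical. We write $\sA=\sA_z$.

\subsection{Invariant vectors}
Let $k$ be an algebraic closure of $\resk$. Let $\underline\sG_{\mathrm{sc}}$ be the simply connected cover of the derived group of $\underline\sG$. The image $\sG^+$ of $\underline\sG_{\mathrm{sc}}(\resk)$ in $\sG$ is the subgroup generated by the $p$-elements, and $\sG=\sT\sG^+$.

Call an irreducible algebraic representation of $\underline\sG_{\mathrm{sc}}$ over $k$ \emph{small} if its dimension and weights satisfy the bounds in (P1). Its highest weight is then restricted, so it remains irreducible on $\underline\sG_{\mathrm{sc}}(\resk)$ \cite[\S13]{Steinberg1968}. The next lemma adapts the idea behind the local structure theorem of Brion, Luna and Vust \cite{BLV1986}.

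\begin{lemma}\label{lem:free}
Let $L$ be small and non-trivial, and let $0\neq v\in L$. There is a proper parabolic $\resk$-subgroup whose unipotent radical has no non-trivial $\resk$-point fixing $v$.
\end{lemma}

\begin{proof}
The translates of $v$ by rational points span $L$. After conjugating, we may assume that $v$ has a non-zero component in the lowest weight line, of weight $-\chi_0$. Let $L'$ be the tensor product of the Galois conjugates of $L$ under the first $f$ powers of Frobenius, and let $v'$ be the tensor product of the corresponding conjugates of $v$. A rational point fixing $v$ fixes $v'$. The lowest weight of $L'$ is $-\chi$, where $\chi=\sum_{i=1}^f\varphi^i\chi_0$. This weight $\chi$ is dominant, non-zero and $\varphi$-invariant. So the roots $\alpha$ with $\langle\chi,\alpha^\vee\rangle>0$ define the unipotent radical $\underline\sN$ of a proper parabolic $\resk$-subgroup. These roots satisfy $\langle\chi,\alpha^\vee\rangle<p$.

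Give the simple roots in $\underline\sN$ degree $1$ and the others degree $0$. Grade $L'$ accordingly, with the weight $-\chi$ in degree $0$. A root of degree $0$ is orthogonal to every $\varphi^i\chi_0$, so its root group fixes the lowest weight vector of each factor. Hence the degree $0$ part of $L'$ is the lowest weight line. Let $v_0\neq0$ be the component of $v'$ in this line.

Let $1\neq u=\prod u_\alpha(c_\alpha)\in\underline\sN(k)$, and let $j$ be the least degree of a root with $c_\alpha\neq0$. The degree $j$ component of $uv'-v'$ is $\sum_{\deg\alpha=j}c_\alpha X_\alpha v_0$, where the $X_\alpha$ are Chevalley root vectors. The vectors $X_\alpha v_0$ have distinct weights. They are non-zero, because $X_{-\alpha}X_\alpha v_0=\langle\chi,\alpha^\vee\rangle v_0\neq0$. Thus $uv'\neq v'$.
\end{proof}

\begin{lemma}\label{lem:invariant}
Let $Y$ be a finite-dimensional $k[\sG^+]$-module, each of whose composition factors is small after twisting by an automorphism of $k$. If $v\in Y$ is fixed by all the $p$-elements of $\sA$, then it is fixed by $\sG^+$.
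\end{lemma}

\begin{proof}
By \cite[Theorem A]{Guralnick1999}, a finite linear group in characteristic $p$, of degree at most $p-2$ and with no non-trivial normal $p$-subgroup, is completely reducible. The group $\underline\sG_{\mathrm{sc}}(\resk)$ is a product of quasi-simple groups with centres of order prime to $p$. So no quotient of $\sG^+$ has a non-trivial normal $p$-subgroup. It follows that $H^1(\sG^+,L)=0$ whenever $\dim L\leq p-3$. Hence $H^1(\sG^+,Y')=0$ for every submodule $Y'$ of $Y$.

We argue by induction on $\dim Y$, and may assume that $v\neq0$ generates $Y$. The image of $v$ in a simple quotient of $Y$ is non-zero and is fixed by every group $\sA\cap\sN$. By Proposition~\ref{prop:xi}(iii) and Lemma~\ref{lem:free}, that quotient is trivial. By the vanishing of $H^1$, we have $Y=k\oplus Y'$. Apply the induction hypothesis to the component of $v$ in $Y'$.
\end{proof}

\subsection{Surjectivity}

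\begin{proposition}\label{prop:Gplus}
We have $\sG^+\subseteq\sA$.
\end{proposition}

\begin{proof}
Let $R\subseteq J_0$ be the preimage of $\sG^+$, and put $Q=G_{x,0}\cap G_z$. We prove by induction on the jumps $t\geq0$ of the filtration that
\begin{equation}\label{eq:induction}
R\subseteq J_+G_{x,t+}Q.
\end{equation}
For large $t$ this says that $R\subseteq J_+Q$, which is the assertion.

The image of $Q$ in $G_{x,0:0+}$ is the parabolic subgroup $\sP$ defined by the direction of $[x,z]$. The $p$-elements of $\sA$ fix the top exterior power of the Lie algebra of $\underline\sP$, which is a line in an exterior power of $\sV_0$. By Lemma~\ref{lem:invariant}, so does $\sG^+$. The stabilizer of this line in $G_{x,0:0+}$ is $\sP$. This proves \eqref{eq:induction} for $t=0$.

Now let $t>0$ and suppose that $R\subseteq J_+G_{x,t}Q$. Put $R'=R\cap G_{x,t}Q$ and $R'_+=R'\cap J_+$. Then $R=J_+R'$ and $R'/R'_+=\sG^+$. The finite set
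\[
\mathbb A=G_{x,t}Q/G_{x,t+}Q
\]
is a torsor under $W=G_{x,t}/G_{x,t+}(G_{x,t}\cap Q)$, which is a quotient of $\sV_t$. The group $R'$ acts on $\mathbb A$ by affine transformations, whose linear parts are given by conjugation on $W$. Since $R'_+\subseteq G_{x,0+}$, it acts by translations, through an $R'$-stable subgroup $W'\subseteq W$. Hence $\sG^+$ acts affinely on $\mathbb A/W'$. The base point $o$ is fixed by the image of $R\cap Q$, which is $\sA\cap\sG^+$.

This affine space is the fibre over $1$ in an extension of $\mathbb F_p[\sG^+]$-modules
\[
0\longrightarrow W/W'\longrightarrow Y\longrightarrow\mathbb F_p\longrightarrow0.
\]
The module $\sV_t\otimes_{\mathbb F_p}k$ is a sum of twists of $\sV_t\otimes_{\resk}k$ by automorphisms of $k$. So by (P1), Lemma~\ref{lem:invariant} applies to $Y\otimes_{\mathbb F_p}k$, and $\sG^+$ fixes $o$. This means that $R'\subseteq R'_+G_{x,t+}Q$, which gives \eqref{eq:induction}.
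\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $\underline\sZ$ be the maximal central torus of $\underline\sG$. The group $G^0_{[x]}$ acts on it through a finite group of algebraic automorphisms, of order at most $m$. By Clifford theory, at most $m$ characters of $\sZ$ occur in $\tilde\sigma$. At least $[\sZ:\sZ\cap\sA]$ characters of $\sZ$ occur in $\Ind_{\sA}^{\sG}\xi$. So Proposition~\ref{prop:xi}(ii) gives $[\sZ:\sZ\cap\sA]\leq m$. By Lang's theorem, $[\sG:\sZ\sG^+]$ is at most the order of the centre of $\underline\sG_{\mathrm{sc}}$, hence at most $2^n$. With Proposition~\ref{prop:Gplus}, we obtain $[\sG:\sA]\leq2^nm$.

Let $C\subset T_0$ be the subgroup of order prime to $p$ lifting $\sT\cap\sA$. By (P2), its connected centralizer in $\bG$ is $\mathbf M$. By Lemma~\ref{lem:coprime}, some $z_1\in J_+z$ lies in $\buil(M)$. The compact central subgroup $T_0$ of $M$ fixes $z_1$, so $\sT\subseteq\sA_{z_1}=\sA$. Hence $\sA\supseteq\sT\sG^+=\sG$.
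\end{proof}

\section{The distance to a typical point}\label{sec:distance}

To apply \eqref{eq:Jplus} we need to know that typical points are close to $x$.

\subsection{A bound for all groups}

\begin{theorem}\label{thm:distance}
Let $p\geq5$ and $r_0\geq2$. Then every typical point $z$ is fixed by $G_{x,4}$.
\end{theorem}

\begin{lemma}\label{lem:polynomial}
Let $\Phi$ be a reduced root system and $\alpha\in\Phi$. The characteristic function of $\alpha$ on $\Phi\cup\{0\}$ is a polynomial of degree at most $4$, with coefficients in $\Z[1/6]$, in the functions $\beta\mapsto\langle\beta,\gamma^\vee\rangle$ for $\gamma\in\Phi$.
\end{lemma}

\begin{proof}
Put $u(\beta)=\langle\beta,\alpha^\vee\rangle$. This vanishes at $0$ and outside the irreducible component of $\alpha$. If $\alpha$ is long in its component, then $u(\beta)\in\{0,\pm1\}$ for $\beta\neq\pm\alpha$, and we take $\frac1{24}u(u+2)(u^2-1)$.

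Otherwise, let $c\in\{2,3\}$ be the ratio of the squared root lengths in that component, and put $\ell(\beta)=|\beta|^2/|\alpha|^2$ on it. This is an integral quadratic form in the coordinates of $\beta$ with respect to the simple roots. The Cartan matrix has determinant $1$ or $2$, so $\ell$ is a quadratic form over $\Z[1/2]$ in the given functions. For short $\beta\neq\pm\alpha$ we have $\ell=1$ and $u\in\{0,\pm1\}$. For long $\beta$ we have $\ell=c$ and $u\in\{0,\pm c\}$. So we may take
\[
\tfrac1{24}\,u(u+2)\bigl(u^2-1-(c+1)(\ell-1)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
Since $x$ is a vertex of $\buil(G^0)$, there is a tame elliptic maximal torus $\bS$ of $\bG^0$ whose apartment, over a tame Galois splitting field $E$, contains $x$ \cite[Lemma 3.4.4]{Kaletha2019}. It is also elliptic in $\bG$. Let $\Phi=\Phi(\bG,\bS)$, let $\mathfrak s$ be the Lie algebra of $\bS$, and let $\resk_E$ be the residue field of $E$. The graded space
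\[
\bar\g=\bigoplus_{a\in\mathbb R}\g(E)_{x,a:a+}
\]
is the sum of weight spaces $\bar\g_\beta$ for $\beta\in\Phi\cup\{0\}$. For $c\in\mathbb R$, let $\bar\g^{\,c}$ be the graded subspace which in degree $a$ is the image of $\g(E)_{x,a}\cap\g(E)_{z,a+c}$.

\emph{Step 1: if $c>0$, then $\bar\g^{\,c}\cap\bar\g_\beta=0$ for all $\beta\in\Phi\cup\{0\}$.} Otherwise there is a weight vector $X$ with $v_x(X)=a$ and $X=X'+X''$, where $X'\in\g(E)_{x,a}\cap\g(E)_{z,a+c}$ and $X''\in\g(E)_{x,a+}$. For $w\in(x,z]$ close to $x$, we have $v_w(X')>a$ by concavity and $v_w(X'')>a$ by continuity. Hence $v_w(X)>v_x(X)$, contrary to Lemma~\ref{lem:weight}.

\emph{Step 2: every element of $\mathfrak s(E)_{0:0+}=X_*(\bS)\otimes\resk_E$ maps $\bar\g^{\,c}$ into $\bar\g^{\,c-1}$.} The space $\mathfrak s(E)_{0:0+}$ is spanned by the classes of elements $b^{-1}Y$, where $Y\in\mathfrak s(F)_t$ for some $0<t\leq1$ and $b\in E$ has valuation $t$. Indeed, it is a sum of eigenspaces for the inertia group. Multiplication by a suitable such $b$ carries each eigenspace onto the inertia invariants of $\mathfrak s(E)_{t:t+}$. These are spanned by Galois invariants, which lift to $\mathfrak s(F)_t$ because $E/F$ is tame.

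Given $Y$ and $b$, choose $s\in S_t\subseteq H_+$ corresponding to $Y$ under the Moy--Prasad isomorphism. By Theorem~\ref{thm:positive}, there is an element $h\in G_z\cap sG_{x,s_0+}$. Since $t\leq1\leq s_0$, the operator $b^{-1}(\Ad h-1)$ preserves each $\g(E)_{x,a}$ and induces $\ad(b^{-1}Y)$ on $\bar\g$. Since $h$ fixes $z$, this operator maps each $\g(E)_{z,a}$ into $\g(E)_{z,a-t}$. This proves the claim.

\emph{Step 3.} By Step 2 and Lemma~\ref{lem:polynomial}, for $\alpha\in\Phi$ the projection onto $\bar\g_\alpha$ maps $\bar\g^{\,c}$ into $\bar\g^{\,c-4}$. Let $c>4$. By Step 1 all these projections vanish on $\bar\g^{\,c}$, so $\bar\g^{\,c}$ lies in the zero weight space. By Step 1 again, $\bar\g^{\,c}=0$.

Now choose an apartment over $E$ containing $x$ and $z$. A root vector for one of its roots $\gamma$ gives a non-zero element of $\bar\g^{\,\gamma(z-x)}$. Hence $|\gamma(z-x)|\leq4$ for all $\gamma$, and so $\bG(E)_{x,4}\subseteq\bG(E)_{z,0}$.
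\end{proof}

Under these hypotheses the typical points have bounded image in $\buil^{\red}(G)$. It follows that there are only finitely many conjugacy classes of types on maximal compact subgroups.

\subsection{Symplectic groups}\label{subsec:symplectic}
Let $G=\Sp(V)$. We use the description of the building in \cite{BS2009,Lemaire2009}. A point $w$ corresponds to a self-dual valuation (additive norm) on $V$, which we also denote by $v_w$. Any two of these are split by a common symplectic basis. For $t>0$, the group $G_{w,t}$ consists of those $g$ for which $g-1$ raises $v_w$ by at least $t$.

There is an orthogonal decomposition $V=\bigoplus_{i\geq0}V_i$ with $G^0=\Sp(V_0)\times\prod_{i\geq1}\mathrm U(V_i)$. For $i\geq1$, the space $V_i$ is skew-Hermitian over a tame extension $E_i$ of $F$ with a non-trivial involution, and its symplectic form is obtained by taking the trace. Put $E_0=F$. The valuation $v_x$ is a direct sum of self-dual $E_i$-valuations on the $V_i$.

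\begin{theorem}\label{thm:symplectic}
Let $G=\Sp(V)$, $p>p_0$ and $r_0\geq1$. Then every typical point $z$ is fixed by $G_{x,1/2}$.
\end{theorem}

\begin{proof}
Let $\gr_a$ denote the graded pieces for $v_x$, and let $\resk_i$ be the residue field of $E_i$. Since $x$ is a vertex of $\buil(G^0)$, the centre of $\underline\sG$ contains no non-trivial split torus. Hence $\gr_aV_i\neq0$ only if $2a\in\val(E_i^\times)$. In that case $\sG$ acts on $\gr_aV_i$ as the full symplectic, unitary or special orthogonal group of a form over $\resk_i$, and the split $\mathrm{SO}_2$ does not occur. So $\gr_aV_i$ is an irreducible $\resk_i[\sG]$-module. If $2a\in\Z$, the group is symplectic or unitary, and the module is irreducible already over $\resk[\sG]$: a symplectic group is transitive on non-zero vectors, and the scalars in a unitary group span $\resk_i$.

For $\bar v\in\gr_aV$, let $\zeta(\bar v)$ be the supremum of $v_z$ on the lifts of $\bar v$. By Theorem~\ref{thm:finite} and Proposition~\ref{prop:xi}(i), the function $\zeta$ is invariant under $\sG$ and under the sign changes on the $V_i$. In particular, the filtration of $\gr_aV$ defined by $\zeta$ is the direct sum of its restrictions to the $\gr_aV_i$.

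Fix $i$. Let $\zeta^-(a)$ and $\zeta^+(a)$ be the least and greatest values of $\zeta$ on the non-zero elements of $\gr_aV_i$. By self-duality, $\zeta^+(j-a)=j-\zeta^-(a)$ for $j\in\Z$. We claim that
\begin{equation}\label{eq:monotone}
\zeta^-(a)\geq\zeta^+(j-a)\qquad\text{for }j=\lfloor2a\rfloor.
\end{equation}
If $2a=j$, this holds by irreducibility over $\resk[\sG]$. Otherwise the ramification index $e$ of $E_i/F$ is at least $2$, and $2a-j$ is a positive multiple of $1/e$. Let $c\in E_i$ be skew of valuation $1/e$. Apply Theorem~\ref{thm:positive} to the element of $G^0_{x,0+}$ acting by $(2+c)/(2-c)$ on $V_i$ and trivially on the other summands. Since $1/e\leq s_0$, we get $h\in G_z$ such that $h-1$ induces multiplication by $c$ on $\gr V_i$. So multiplication by $c$ does not decrease $\zeta$.

The same then holds for every element of $\gr_{1/e}E_i$. Indeed, if the involution is trivial on $\resk_i$ then all these elements are skew, and otherwise $\resk_i$ is spanned by scalars coming from $\sG$. Taking products, it holds for $\gr_{2a-j}E_i$. By irreducibility, $\gr_aV_i$ is spanned by $(\gr_{2a-j}E_i)\,\sG\,\bar v$ for any non-zero $\bar v\in\gr_{j-a}V_i$. This proves \eqref{eq:monotone}.

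It follows that $\zeta^-(a)\geq\lfloor2a\rfloor/2$, and by duality that $\zeta^+(a)\leq\lceil2a\rceil/2$. These bounds hold for every $i$, hence on all of $\gr_aV$. So if $u$ is a non-zero multiple of a vector in a basis splitting $v_x$ and $v_z$, then
\[
\tfrac12\lfloor2v_x(u)\rfloor\leq v_z(u)\leq\tfrac12\lceil2v_x(u)\rceil.
\]
For two such vectors, $v_x(u')\geq v_x(u)+\frac12$ therefore implies $v_z(u')\geq v_z(u)$. Hence an endomorphism which raises $v_x$ by at least $\frac12$ does not lower $v_z$. Thus $G_{x,1/2}\subseteq G_z$.
\end{proof}

\section{The unicity of types}\label{sec:unicity}

At a point fixed by $J_+$ we can list the types exactly.

\begin{proposition}\label{prop:list}
Suppose that $J_+$ fixes $z$, and put $B=G^0_x\cap G_z$. The types contained in $\tau(z)$ are precisely the representations
\[
\Ind_{BJ_+}^{G_z}(\xi\otimes\kappa),
\]
where $\xi$ runs over the irreducible representations of $B/G^0_{x,0+}$ such that every component of $\Ind_B^{G^0_x}\xi$ occurs in $\tilde\sigma$.
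\end{proposition}

\begin{proof}
We have $J\cap G_z=BJ_+$. Any $\xi$ as in the statement occurs in $\tilde\sigma$, so $\xi\otimes\kappa$ is realized on a subspace $\cV_\xi\subseteq\cV$. The induced representation is the $G_z$-span of $\cV_\xi$. By Lemma~\ref{lem:isotypic}, its $\theta$-isotypic subspace is its intersection with $\cV$, which is $\cV_\xi$. So it contains $\xi\otimes\kappa$ exactly once, and is irreducible by Frobenius reciprocity.

An irreducible representation of $G$ containing it contains a component of $\Ind_{BJ_+}^J(\xi\otimes\kappa)=(\Ind_B^{G^0_x}\xi)\otimes\kappa$. Each such component is a $\tilde J$-conjugate of $\lambda$. Hence the induced representation is a type. Conversely, by Proposition~\ref{prop:xi}, every type in $\tau(z)$ embeds in one of these irreducible representations.
\end{proof}

\begin{theorem}\label{thm:classification}
Let $p\geq5$ and $r_0\geq8$. Then $J_+$ fixes every typical point. Consequently, every type on a maximal compact subgroup is conjugate to one of those in Proposition~\ref{prop:list}.
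\end{theorem}

\begin{proof}
Since $s_0\geq4$, this follows from Theorem~\ref{thm:distance} and \eqref{eq:Jplus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $z$ be typical. In case (a), $J_+$ fixes $z$ by Theorem~\ref{thm:classification}. In case (b), it does so by Theorem~\ref{thm:symplectic} and \eqref{eq:Jplus}. In case (c), $\bG^0$ is the centralizer of a subtorus of $\bT$, so $\mathbf M\subseteq\bG^0$. By Theorem~\ref{thm:finite}, some $z_1\in J_+z$ lies in $\buil(G^0)$. Proposition~\ref{prop:projection} gives $[z_1]=[x]$, and hence $[z]=[x]$.

So in all cases $J_+$ fixes $z$. Theorem~\ref{thm:finite} and Proposition~\ref{prop:xi}(i) now show that $B=G^0_x\cap G_z$ contains $\Zb G^0_{x,0}$. The description of the types follows from Proposition~\ref{prop:list}, after conjugating by $G^0_{[x]}$ so that $\xi$ occurs in $\sigma$.

If $G^0_x=\Zb G^0_{x,0}$, or in case (c), we have $B=G^0_x$, and so $(BJ_+,\xi\otimes\kappa)=(J,\lambda)$. In case (c), every type on a maximal compact subgroup is thus conjugate to $(G_x,\Ind_J^{G_x}\lambda)$.
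\end{proof}

\begin{remark}
The bound $p>p_0$ can often be avoided. If $G^0$ is a torus, then $G^0_x=\Zb$. So Conjecture~\ref{conj:unicity} holds for $p\geq5$ and $r_0\geq8$, by Theorem~\ref{thm:classification} and Proposition~\ref{prop:xi}(i). If $\bG^0$ is the connected centralizer of a finite subgroup of $Z^0$ of order prime to $p$, then the conclusions of case (c) hold for every odd $p$. Indeed, Proposition~\ref{prop:xi}(i) and Lemma~\ref{lem:coprime} then show directly that $J_+z$ meets $\buil(G^0)$.
\end{remark}

\section{Counterexamples}\label{sec:counter}

In this section $\bG$ is semisimple, so that $\tilde J=J$ and $\tilde\lambda=\lambda$. All the examples rest on the following observation.

\begin{lemma}\label{lem:induced}
Let $K$ be a compact open subgroup, and suppose that $\lambda=\Ind_{J\cap K}^J\lambda'$. Then $\tau=\Ind_{J\cap K}^K\lambda'$ is a type. If $J_+\not\subseteq K$, then $(K,\tau)$ contains no conjugate of $(J_+,\kappa)$.
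\end{lemma}

\begin{proof}
We have $\cInd_K^G\tau=\pi$. By Frobenius reciprocity, $\tau$ is a type and has multiplicity one in $\pi$. Its unique copy lies in the $K$-span of $\cV$. If $(K,\tau)$ contains $({}^gJ_+,{}^g\kappa)$, then this copy meets $g\cV$ non-trivially, by Lemma~\ref{lem:isotypic}. Hence $g\in KJ$, and then ${}^gJ_+\subseteq K$ implies $J_+\subseteq K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
\emph{The datum.} Put $e_1=2e$ and $e_2=e$. For $i=1,2$ let $E_i=F(\varpi_i)$, where $\varpi_i^{e_i}=\varpi$, with the involution $\bar\varpi_i=-\varpi_i$. These extensions are tame. Give $V_i=E_i$ the symplectic form
\[
\langle a,b\rangle=e_i^{-1}\tr_{E_i/F}(\varpi_ia\bar b).
\]
Let $V=V_1\perp V_2$ and $G=\Sp(V)$. Writing $E_i^1=\{a\mid a\bar a=1\}$, set
\[
G^0=E_1^1\times E_2^1,\qquad G^1=E_1^1\times\Sp(V_2),\qquad G^2=G.
\]
In the terms of \S\ref{subsec:symplectic}, the point $x$ is given by $v_x=\val+\frac1{2e_i}$ on $V_i$. So the jumps of $V_1$ are the odd multiples of $\frac1{4e}$, and those of $V_2$ are the odd multiples of $\frac1{2e}$. Each non-zero $\gr_aV$ is a line.

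Put $r_0=1-\frac3e$ and $r_1=1-\frac3{2e}$, so that $0<r_0<r_1$. The elements $c_1=\varpi_1^{3-2e}$ and $c_2=\varpi_2^{3-e}$ are skew, of valuations $-r_1$ and $-r_0$. Fix a character $\psi$ of $F$ which is trivial on $\mathfrak p$ but not on $\mathfrak o$. Let $\phi^1$ be a character of $E_1^1$ equal to $a\mapsto\psi(\tr(c_1(a-1)))$ on $(E_1^1)_{r_1}$, inflated to $G^1$. Define $\phi^0$ in the same way from $c_2$ on $(E_2^1)_{r_0}$, and inflate it to $G^0$. Take $\phi^2$ and $\sigma$ to be trivial.

The exponent defining $c_i$ is odd and $e_i$ is a power of $2$. So the conjugates of $c_i$ are its multiples by all the $e_i$th roots of unity. These conjugates, and the differences between distinct ones, all have valuation $\val c_i$. This is Yu's genericity condition GE1 for $\phi^1$ and $\phi^0$. Condition GE2 follows because $p$ is odd \cite[Lemma 8.1]{Yu2001}. We therefore have a cuspidal datum, with
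\[
J=J^1G_{x,s_1},\qquad J^1=G^0G^1_{x,s_0},\qquad s_1=\tfrac12-\tfrac3{4e}.
\]

Put $\cW=G_{x,s_1:s_1+}\cong\g_{x,s_1:s_1+}$. Since $s_1$ is an odd multiple of $\frac1{4e}$, the elements of $\cW$ interchange $\gr V_1$ and $\gr V_2$. So the central element $\iota=(1,-1)$ of $G^1$ acts on $\cW$ by $-1$, and $\cW=\cJ^2/\cJ^2_+$. By \cite[\S11]{Yu2001}, the pairing $\theta([\,\cdot\,,\cdot\,])$ on $\cW$ is the composite of $\psi$ with a non-degenerate alternating $\resk$-bilinear form.

\emph{The maximal compact subgroup.} Let $K$ be the stabilizer of the lattice
\[
\Lambda=\mathfrak o_{E_1}\oplus\varpi_2^{-e/2}\mathfrak o_{E_2}.
\]
The form is unimodular on the second summand, and is $\varpi$ times a unimodular form on the first. Hence $K$ is the stabilizer of a vertex, and is a maximal compact subgroup. It contains $J^1$, since $J^1$ preserves $V_1$, $V_2$ and $v_x$.

Let $u=\varpi_2^{-e/2}\in\Lambda$ and $w=\varpi_1^{-1}\notin\Lambda$. Then $v_x(u)=-\frac12+\frac1{2e}$ and $v_x(w)=-\frac1{4e}$, so $v_x(w)-v_x(u)=s_1$. Moreover,
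\[
\{v\in V\mid v_x(v)>v_x(w)\}\subseteq\Lambda\subseteq\{v\in V\mid v_x(v)\geq v_x(u)\}.
\]
So $g\in G_{x,s_1}$ lies in $K$ if and only if $g-1$ induces the zero map from the line $\gr_{v_x(u)}V$ to the line $\gr_{v_x(w)}V$. This is the vanishing of one $\resk$-linear form on $\cW$. To see that the form is non-zero, take $u^*=\pm\varpi_2^{e/2-1}$ with $\langle u^*,u\rangle=1$. The map $v\mapsto\langle u^*,v\rangle w+\langle w,v\rangle u^*$ lies in $\g_{x,s_1}$ and sends $u$ to $w$.

Thus $G_{x,s_1}\cap K$ is the preimage of a hyperplane $\cW'\subset\cW$. In particular, $J_+\not\subseteq K$ and $J\cap K=J^1(G_{x,s_1}\cap K)$.

\emph{The type.} Let $\mathcal L\subseteq\cW'$ be the line orthogonal to $\cW'$, and let $D$ be its preimage in $G_{x,s_1}$. The group $J^1$ preserves $\cW'$ and the pairing, so $D$ is normal in $J$. Since $\mathcal L$ is isotropic, $\theta|_{G_{x,s_1+}}$ has exactly $q$ extensions to characters of $D$, and $\lambda|_D$ is a sum of such extensions. By non-degeneracy, $G_{x,s_1}$ permutes them transitively, and the stabilizer of each is $G_{x,s_1}\cap K$.

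The extensions form a torsor under the dual of $\mathcal L$, a group of odd order on which $\iota$ acts by inversion. So $\iota$ fixes exactly one extension $\chi$. Since $\iota$ is central in $J^1$, the whole of $J^1$ fixes $\chi$. The stabilizer of $\chi$ in $J$ is therefore $J\cap K$. By Clifford theory, $\lambda$ is induced from $J\cap K$, and Lemma~\ref{lem:induced} gives the required type.

Taking $e=4$ gives $\Sp_{12}(F)$. As $e$ grows, $r_0=1-3/e$ tends to $1$, and the construction is available for every odd $p$. So the constant in Theorem~\ref{thm:2}(b) is optimal.
\end{proof}

The last two examples occur at arbitrarily large depth. They account for the remaining qualifications in Theorem~\ref{thm:2}. In both, $E/F$ is a ramified quadratic extension and $d=1$.

\begin{example}\label{ex:component}
Let $q\geq5$, let $D$ be the quaternion division algebra over $F$, and put
\[
G=\{(g,\delta)\in\GL_2(F)\times D^\times\mid\det g=\mathrm{Nrd}\,\delta\}/F^\times.
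\]
Its building is the tree of $\mathrm{PGL}_2(F)$. Let $G^0$ be the compact twisted Levi subgroup defined by $g\in E^\times$. Then $x$ is the midpoint of an edge, and this edge is inverted by the elements of $G^0$ with $\val\det g$ odd. Let $\phi^0$ be the inflation of a generic character of $E^\times/F^\times$.

The image of $G^0$ in $D^\times/F^\times(1+\mathfrak p_D)$ is dihedral of order $q+1$. Let $\sigma$ be an irreducible two-dimensional representation of this image. It is induced from the cyclic subgroup on which $\val\det g$ is even. So $\lambda$ is induced from $J\cap K$, where $K$ is the stabilizer of an endpoint of the edge. By Lemma~\ref{lem:induced}, the maximal compact subgroup $K$ carries a type. But $K$ inverts no edge, so it contains no conjugate of $J$. Thus one cannot always take $B=G^0_x$ in Theorem~\ref{thm:2}.
\end{example}

\begin{example}\label{ex:three}
Let $q=3$. Give $V=E^2$ the anisotropic Hermitian form $h(a,b)=a_1\bar b_1+a_2\bar b_2$ and the symplectic form $\tr(\varpi_Eh)$, where $\varpi_E$ is a skew uniformizer. Take $G=\Sp(V)$ and $G^0=\mathrm U(h)$, with a generic character factoring through the determinant. Then $J/J_+$ is the orthogonal group of $a_1^2+a_2^2$ over $\mathbb F_3$, which is dihedral of order $8$. Its two-dimensional irreducible representation $\sigma$ is induced from the diagonal subgroup.

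The preimage of this subgroup is $J\cap G_z$, where $z$ is the vertex defined by the lattice $\mathfrak o_E\oplus\varpi_E^{-1}\mathfrak o_E$. By Lemma~\ref{lem:induced}, $z$ is typical. Yet $\sA_z=\{\pm1\}$ has index $2$ in $\sG$. So Theorem~\ref{thm:1}(ii) and Theorem~\ref{thm:2} fail for $p=3$.
\end{example}

\begin{thebibliography}{BLV86}

\bibitem[BH99]{BH1999}
M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss., vol.~319, Springer, 1999.

\bibitem[BK98]{BushnellKutzko1998}
C.~J. Bushnell and P.~C. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. (3) \textbf{77} (1998), 582--634.

\bibitem[BLV86]{BLV1986}
M.~Brion, D.~Luna and Th.~Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. \textbf{84} (1986), 617--632.

\bibitem[BS09]{BS2009}
P.~Broussous and S.~Stevens, \emph{Buildings of classical groups and centralizers of Lie algebra elements}, J. Lie Theory \textbf{19} (2009), 55--78.

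\bibitem[BZ76]{BZ1976}
I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem[Fin21a]{Fintzen2021a}
J.~Fintzen, \emph{On the construction of tame supercuspidal representations}, Compos. Math. \textbf{157} (2021), 2733--2746.

\bibitem[Fin21b]{Fintzen2021b}
J.~Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. (2) \textbf{193} (2021), 303--346.

\bibitem[Gur99]{Guralnick1999}
R.~M. Guralnick, \emph{Small representations are completely reducible}, J. Algebra \textbf{220} (1999), 531--541.

\bibitem[Hen02]{Henniart2002}
G.~Henniart, \emph{Sur l'unicit\'e des types pour $\GL_2$}, appendix to a paper of C.~Breuil and A.~M\'ezard, Duke Math. J. \textbf{115} (2002), 205--310.

\bibitem[HM08]{HM2008}
J.~Hakim and F.~Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008), Art. ID rpn005.

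\bibitem[Isa76]{Isaacs1976}
I.~M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem[Kal19]{Kaletha2019}
T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019), 1071--1170.

\bibitem[KY17]{KimYu2017}
J.-L. Kim and J.-K. Yu, \emph{Construction of tame types}, Representation theory, number theory, and invariant theory, Progr. Math., vol.~323, Birkh\"auser, 2017, pp.~337--357.

\bibitem[Lat17]{Latham2017}
P.~Latham, \emph{The unicity of types for depth-zero supercuspidal representations}, Represent. Theory \textbf{21} (2017), 590--610.

\bibitem[Lat18]{Latham2018}
P.~Latham, \emph{On the unicity of types in special linear groups}, Manuscripta Math. \textbf{157} (2018), 445--465.

\bibitem[Lem09]{Lemaire2009}
B.~Lemaire, \emph{Comparison of lattice filtrations and Moy--Prasad filtrations for classical groups}, J. Lie Theory \textbf{19} (2009), 29--54.

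\bibitem[LN19]{LN19}
P.~Latham and M.~Nevins, \emph{On the unicity of types for toral supercuspidal representations}, Representations of reductive $p$-adic groups, Progr. Math., vol.~328, Birkh\"auser, 2019, pp.~175--190.

\bibitem[LN21]{LN21}
P.~Latham and M.~Nevins, \emph{Typical representations via fixed point sets in Bruhat--Tits buildings}, Represent. Theory \textbf{25} (2021), 1021--1048. Numbering refers to the 2019 version, arXiv:1909.05895.

\bibitem[Pas05]{Paskunas2005}
V.~Pa\v{s}k\=unas, \emph{Unicity of types for supercuspidal representations of $\GL_N$}, Proc. London Math. Soc. (3) \textbf{91} (2005), 623--654.

\bibitem[PY02]{PrasadYu2002}
G.~Prasad and J.-K. Yu, \emph{On finite group actions on reductive groups and buildings}, Invent. Math. \textbf{147} (2002), 545--560.

\bibitem[Ste68]{Steinberg1968}
R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

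\bibitem[Tit79]{Tits1979}
J.~Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math., vol.~33, part~1, Amer. Math. Soc., 1979, pp.~29--69.

\bibitem[Yam19]{Yamamoto2019}
Y.~Yamamoto, \emph{On the types for supercuspidal representations of inner forms of $\GL_N$}, arXiv:1909.10748.

\bibitem[Yu01]{Yu2001}
J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001), 579--622.

\end{thebibliography}

\end{document}
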